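\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\mm}{\mathfrak m}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\lieh}{\mathfrak h}
\newcommand{\lieH}{\mathfrak H}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lb}{\mathbf{L}}

\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lind}{ld}
\DeclareMathOperator{\linp}{lin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}

\theoremstyle{remark}
\newtheorem{quest}[thm]{\bf Question}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}
\title[Finite complexity over Koszul algebras]{The linearity defect and Poincar\'e series of modules of finite complexity over Koszul algebras}
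\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Koszul algebra can have modules of infinite linearity defect, and even modules with irrational Poincar\'e series. We show that neither occurs unless the Betti numbers grow exponentially. Over every commutative Koszul algebra, in any characteristic, a module of finite complexity has finite linearity defect, its Ext module is noetherian, and its Betti numbers are eventually given by a quasi-polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative standard graded algebra over a field $k$, with graded maximal ideal $\mm$. By a {\it finite module} we mean a finitely generated graded $R$-module or, more generally, a finitely generated $R_\mm$-module. The Betti numbers $\beta_n(M)=\dim_k\Tor^R_n(k,M)$ of such a module are the coefficients of its Poincar\'e series
$$
P^R_M(t)=\sum_{n\ge0}\beta_n(M)t^n.
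$$
If $R$ is a Koszul algebra, then $P^R_k(t)$ is a rational function. For other modules rationality can fail \cite{Ja}, and the series that are rational need not have a common denominator \cite{Roos05}.

Herzog and Iyengar \cite{HIy} traced these failures to the {\it linearity defect} $\lind_RM$ (see Section \ref{sect_background}): as long as it is finite, $P^R_M(t)$ is rational, with a denominator depending only on $R$. An algebra is {\it absolutely Koszul} \cite{IyR} if all its finite graded modules have finite linearity defect. This property is much more restrictive than the Koszul property. Nguyen \cite{Ng} showed that it fails for large families of Veronese subrings and Segre products of polynomial rings, which complements the positive results of \cite{CINR}. It is therefore desirable to know which modules over an arbitrary Koszul algebra behave well.

The natural candidates are the modules with small resolutions. The {\it complexity} $\cx_RM$ is the least integer $d\ge0$ such that $\beta_n(M)=O(n^{d-1})$, and it is infinite if there is no such $d$. How regular the Betti numbers of a module of finite complexity must be is a long-standing problem; see \cite[Sections 4.2 and 4.3]{Avr} and \cite{MP}.

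\begin{quest}
\label{quest_main}
Let $M$ be a module of finite complexity over a Koszul algebra. Is $P^R_M(t)$ rational? Is $\lind_RM$ finite?
\end{quest}

The model case is that of a complete intersection.

\begin{prop}[{\cite{Gu}, \cite[Theorem 5.9]{HIy}}]
\label{prop_ci}
Let $R$ be a complete intersection of quadrics, and let $M$ be a finite module. Then $M$ has finite complexity and finite linearity defect, $P^R_M(t)$ is rational, and $\Ext_R(M,k)$ is a noetherian module over $\Ext_R(k,k)$.
\end{prop}

Avramov, Gasharov and Peeva \cite{AGP} extended rationality to modules of finite complete intersection dimension. In these results the regularity of the resolution comes from the cohomology operators of an embedded deformation. Finite complexity alone does not provide such operators. Gasharov and Peeva \cite{GP} found modules with constant Betti numbers and non-periodic resolutions, hence of infinite complete intersection dimension, over a Koszul algebra with Hilbert series $1+4t+3t^2$. Outside this framework there are results for special rings, such as Lescot's for $\mm^3=0$ \cite{Les}. Recently Kimura \cite{Ki} obtained criteria for exponential growth in terms of the zeros of Hilbert series.

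We answer both parts of Question \ref{quest_main} affirmatively. Write the Hilbert series of $R$ as $h_R(t)/(1-t)^{\dim R}$.

\begin{thm}
\label{thm_main}
Let $R$ be a Koszul algebra over any field, and let $M$ be a finite module of finite complexity. Then:
\begin{enumerate}[\quad\rm(1)]
\item $\lind_RM$ is finite;
\item $\Ext_R(M,k)$ is a noetherian module over $\Ext_R(k,k)$;
\item $h_R(-t)P^R_M(t)$ is a polynomial, and $\beta_n(M)$ is given by a quasi-polynomial for $n\gg0$.
\end{enumerate}
\end{thm}

The hypothesis on the growth can be weakened considerably.

\begin{thm}
\label{thm_gap}
For every Koszul algebra $R$ there is a real number $\alpha>1$ with the following property. If $M$ is a finite module, then either $\beta_n(M)\ge\alpha^n$ for all $n\gg0$, or the conclusions of Theorem \ref{thm_main} hold for $M$.

In particular, the Betti numbers of $M$ grow exponentially whenever $\lind_RM=\infty$ or $P^R_M(t)$ is irrational.
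\end{thm}

Part (1) of Theorem \ref{thm_main} is false without the Koszul hypothesis, as the residue field of $k[x]/(x^3)$ shows. We do not know whether the rationality in part (3) persists over arbitrary local rings.

The proofs use a test complex $C$ of $R$-modules which carries an action of a polynomial ring $S=D[t_1,\ldots,t_j]$ over a division ring $D$. It has two properties. First, $\Ext_R(M,C)$ is finitely generated over $S$ for every $M$. Second, up to a piece with finite-dimensional cohomology, $C$ is a direct sum of shifted copies of $k$. By the second property, $C$ cannot tell the resolution of $M$ from its linear part, except for an error of the size of the Betti numbers of $M$. If these grow polynomially and $j$ is large, the error is an $S$-module of large codimension. Such a module is invisible to $\Ext^i_S(-,S)$ for small $i$, and this transfers finite generation from the resolution to its linear part.

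The division ring comes from Cohn's embedding theorem \cite{Co}. The idea of measuring homology over such a ring is borrowed from the theory of $L^2$-Betti numbers; see \cite{FLS} for a recent application to finiteness properties of groups.

Section \ref{sect_background} collects the background. The finiteness criterion over $S$ is proved in Section \ref{sect_criterion}. We construct $D$ in Section \ref{sect_division} and $C$ in Section \ref{sect_test}. Section \ref{sect_main} contains the proofs of the main theorems, some consequences, and open questions.

\section{Background}
\label{sect_background}

From now on $R$ is a Koszul algebra, and $y_1,\ldots,y_e$ is a basis of $R_1$. Extending the base field does not affect Betti numbers or linearity defects, and the noetherian property descends along it. So we assume that $k$ is algebraically closed. Unadorned tensor products are over $k$.

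\subsection{Linearity defect}
A {\it minimal complex} is a chain complex $G$ of finite free $R_\mm$-modules with $G_n=0$ for $n<0$ and $\partial G\subseteq\mm G$. A {\it linear complex} is a complex of graded $R$-modules with $G_n=R(-n)^{b_n}$ for $n\ge0$ and $G_n=0$ for $n<0$. We regard it as a minimal complex by localizing at $\mm$. In both cases $G^*$ denotes the dual cochain complex of free modules.

Let $F$ be the minimal free resolution of a finite module $M$. Choose bases, and replace each entry of the differential by its class in $\mm/\mm^2=R_1$. The result is a linear complex $\linp F$, the {\it linear part} of $F$; see \cite{EFS,HIy}. The {\it linearity defect} of $M$ is
\[
\lind_RM=\sup\{n: H_n(\linp F)\ne0\}.
\]

\subsection{Koszul duality}
\label{subsect_dual}
Our reference is \cite[Chapters 1 and 2]{PP}. Let $A=\Ext_R(k,k)$. It is the quadratic dual of $R$, generated by the basis $x_1,\ldots,x_e$ of $A_1$ dual to $y_1,\ldots,y_e$. A graded left $A$-module $V$ gives a cochain complex of free $R$-modules
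\[
\Lb(V)=R\otimes V,\qquad \partial=\sum_a y_a\otimes x_a .
\]
The rule $G^*=\Lb(V)$ matches linear complexes $G$ with the non-negatively graded $A$-modules $V$ having finite-dimensional components. Under it, $\linp F$ corresponds to $\Ext_R(M,k)$ with the Yoneda action, up to signs.

The graded $k$-dual of $A$ is a left $A$-module concentrated in degrees $\le0$. It is the union of the finite-dimensional submodules $E_r=\bigoplus_{n\le r}\Hom_k(A_n,k)$, and $E_0=k$. As $R$ is Koszul, $\bigcup_r\Lb(E_r)$ is the minimal free resolution of $k$ over $R$. Dually, $k$ has a free resolution over $A$ whose $n$-th term is $\Hom_k(R_n,k)\otimes A$.

Let $\lieg\subseteq A$ be the homotopy Lie algebra of $R$. It is generated by $A_1$ under graded commutators and squares of odd elements. We use the following result; see \cite[Theorem 10.2.1]{Avr}.

\begin{thm}[Milnor--Moore, Andr\'e, Sj\"odin]
\label{thm_PBW}
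The algebra $A$ is the universal enveloping algebra of $\lieg$. The ordered monomials in a homogeneous basis of $\lieg$, with each odd element occurring at most once, form a basis of $A$.
\end{thm}

In particular $A$ is a graded Hopf algebra. If $V$ is a graded $A$-module and $V'$ is any $A$-module, then $V\otimes V'$ is an $A$-module by the rule
\begin{equation}
\label{eq_tensor}
x(v\otimes v')=xv\otimes v'+(-1)^{|x||v|}v\otimes xv'\qquad(x\in\lieg).
\end{equation}
If $V'$ is graded too, then $\Lb(V)\otimes_R\Lb(V')=\Lb(V\otimes V')$.

\subsection{The Koszul complex}
\label{subsect_K}
Let $K$ be the Koszul complex on $y_1,\ldots,y_e$. Write $K=\bigoplus_{u\ge0}K^{(u)}$ with $K^{(u)}=R_u\otimes\bigwedge R_1$, so that the differential raises $u$ by one. Since $H(K)$ is finite-dimensional, there is an integer $s\ge0$ such that $K$ is exact at $K^{(u)}$ for all $u>s$. We fix such an $s$ for the rest of the paper.

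Choose a homogeneous complement $K'$ of the cycles in $K^{(s)}$. Then $K'\oplus\bigoplus_{u>s}K^{(u)}$ is an acyclic subcomplex of $R$-submodules. Let $\overline K$ be the quotient of $K$ by this subcomplex, and put
\[
N=\Hom_k(\overline K,k)=N_0\oplus\cdots\oplus N_s .
\]
Thus $N$ is a finite-dimensional cochain complex of $R$-modules, concentrated in cohomological degrees $0,\ldots,e$. Its differential maps $N_u$ to $N_{u-1}$, and $R_iN_u\subseteq N_{u-i}$. For every minimal complex $G$, the cohomology of $G^*\otimes_RN$ is $k$-dual to $H(G\otimes_RK)$ in each degree.

\begin{lem}
\label{lem_linear}
Let $G$ be a linear complex with $G^*=\Lb(V)$. Assume that $H(G^*\otimes_RN)$ is finite-dimensional. Then:
\begin{enumerate}[\quad\rm(1)]
\item $H_n(G)=0$ for $n\gg0$;
\item $V$ is a finitely generated $A$-module;
\item $h_R(-t)\sum_n(\dim_kV_n)t^n$ is a polynomial.
\end{enumerate}
\end{lem}
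\begin{proof}
We have $H_n(G\otimes_RK)=0$ for $n\gg0$. Removing one variable at a time from $K$ and applying Nakayama's lemma gives (1).

The space $(V/A_+V)_n$ is dual to the space of cycles of internal degree $n$ in $G_n$. No non-zero such cycle is a boundary, so (2) follows from (1).

Finally, the Hilbert series of $R$ times $\sum_n(\dim_kV_n)(-t)^n$ is the alternating sum of the Hilbert series of the modules $H_n(G)$. This sum is finite, and each term becomes a polynomial when multiplied by $(1-t)^{\dim R}$. This is (3).
\end{proof}

\subsection{Filtered rings}
Let $U$ be a ring with an exhaustive filtration $U_{\le0}\subseteq U_{\le1}\subseteq\cdots$. The {\it order} of a non-zero element $u$ is the least $n$ with $u\in U_{\le n}$. We need Cohn's embedding theorem \cite{Co}, in the form given by algebraic microlocalization.

\begin{thm}[{\cite{vdE}; see also \cite{AVV}}]
\label{thm_micro}
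Assume that $\gr U$ is an Ore domain. There is a division ring $D\supseteq U$ with a complete separated $\Z$-filtration extending that of $U$, such that $u^{-1}\in D_{\le-n}$ for every $u\in U$ of order $n$, and with the following property.

Let $\rho\colon U\to B'$ be a filtered homomorphism to a complete separated filtered ring. Suppose that for every $n$ and every $u$ of order $n$, the element $\rho(u)$ has an inverse in $B'_{\le-n}$. Then $\rho$ extends to a ring homomorphism $D\to B'$.
\end{thm}

\section{A finiteness criterion}
\label{sect_criterion}

In this section $D$ is any division ring, and $S=D[t_1,\ldots,t_j]$ is a polynomial ring in central variables of degree $1$. It is noetherian on both sides.

Let $d\ge0$ be an integer. We call a graded right $S$-module $T$ {\it $d$-small} if $T_n=0$ for $n\ll0$ and
\[
\sum_{m\le n}\dim_DT_m=O(n^d).
\]
We call $T$ {\it $d$-finite} if it has a finitely generated graded submodule with $d$-small quotient. Both classes are closed under graded submodules, quotients and extensions.

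\begin{lem}
\label{lem_grade}
If $T$ is $d$-small, then $\Ext^i_S(T,S)=0$ for $i<j-d$.
\end{lem}
\begin{proof}
Assume first that $T$ is finitely generated. We use induction on $j$, the case $j=0$ being empty. The module $T$ has a finite filtration on whose factors $t_j$ is either zero or injective, so it suffices to treat these two cases.

If $Tt_j=0$, then $\Ext^i_S(T,S)\cong\Ext^{i-1}_{S/(t_j)}(T,S/(t_j))$, and the induction hypothesis applies.

Let $t_j$ be injective on $T\ne0$. Then $\dim_DT_n$ is non-decreasing, so $d\ge1$ and $\dim_DT_n=O(n^{d-1})$. Hence $T/Tt_j$ is $(d-1)$-small. By the previous case, $\Ext_S^{i+1}(T/Tt_j,S)=0$ for $i<j-d$. For these $i$, multiplication by $t_j$ is therefore surjective on the finitely generated graded module $\Ext^i_S(T,S)$, which must be zero.

In general, $T$ is the union of the submodules generated by $\bigoplus_{m\le n}T_m$. The factors of this chain are finitely generated and $d$-small. Vanishing of $\Ext^i_S(-,S)$ passes from the factors of a chain to its union, by Auslander's lemma \cite{Au}.
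\end{proof}

The next statement is in the spirit of the New Intersection Theorem and of Grothendieck's finiteness theorem. The free modules in it may have infinite rank.

\begin{prop}
\label{prop_criterion}
Let $X\colon 0\to X_s\to\cdots\to X_0\to0$ be a complex of graded free right $S$-modules with homogeneous differentials. Assume that $j>s+d$.
\begin{enumerate}[\quad\rm(1)]
\item If each $H_u(X)$ is $d$-finite, then $H(X\otimes_SD)$ is finite-dimensional over $D$.
\item If each $H_u(X)$ is $d$-small, then $H(X\otimes_SD)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Choose a finitely generated graded submodule $H'_u\subseteq H_u(X)$ with $d$-small quotient. By Lemma \ref{lem_grade}, the map
\[
\Ext^i_S(H_u(X),S)\longrightarrow\Ext^i_S(H'_u,S)
\]
is injective for $i\le s$. So its source is a finitely generated left $S$-module. The spectral sequence
\[
\Ext^i_S(H_u(X),S)\Longrightarrow H^{i+u}\Hom_S(X,S)
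\]
shows that $H^n\Hom_S(X,S)$ is finitely generated for $n\le s$. For $n>s$ it is zero, since $X$ has length $s$.

Put $S^{(l)}=S/(t_1,\ldots,t_l)$. Apply $\Hom_S(X,-)$ to the exact sequences
\[
0\longrightarrow S^{(l-1)}\xrightarrow{\ t_l\ }S^{(l-1)}\longrightarrow S^{(l)}\longrightarrow0 .
\]
By induction on $l$, the cohomology of $\Hom_S(X,S^{(l)})$ is finitely generated. For $l=j$ this cohomology is annihilated by all the variables, so it is finite-dimensional over $D$. It is the $D$-dual of $H(X\otimes_SD)$.

(2) Take $H'_u=0$ in the same argument. All the modules that appear are then zero.
\end{proof}

\section{A division ring}
\label{sect_division}

Let $\lieh=\bigoplus_{n\ge2}\lieg_n$, and let $A'$ be the subalgebra of $A$ generated by $\lieh$. Fix $j\ge1$, and form the graded tensor powers
\[
U=(A')^{\otimes j}\subseteq B=A^{\otimes j}.
\]
They are the enveloping algebras of $\lieH=\lieh^{\oplus j}$ and $\lieg^{\oplus j}$. By Theorem \ref{thm_PBW}, $B$ is a free right $U$-module of finite rank. Tensor products of $B$-modules and of $U$-modules are formed as in \eqref{eq_tensor}.

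\begin{lem}
\label{lem_anisotropic}
If $x\in\lieH$ is a non-zero sum of elements of odd degrees, then $x^2\ne0$.
\end{lem}
\begin{proof}
The square of $x$ is the sum of the squares of its $j$ components. Passing to the term of top degree in one component, we may assume that $x\in\lieh$ is homogeneous.

The module $A\otimes_{A'}k$ is the exterior algebra on $A_1$. We compute
\[
\Tor^{A'}(k,k)=\Tor^A(k,A\otimes_{A'}k)
\]
from the resolution of $k$ over $A$ recalled in \ref{subsect_dual}. The resulting complex is the graded dual of $K$, so its homology is finite-dimensional. Hence $k$ has a finite free resolution over $A'$. If $x^2=0$, then $A'$ is free over $k[x]/(x^2)$ by Theorem \ref{thm_PBW}. Then $k$ has finite projective dimension over $k[x]/(x^2)$, a contradiction.
\end{proof}

Filter $U$ by giving the odd elements of $\lieH$ order $1$ and the even elements order $2$. By Theorem \ref{thm_PBW}, $\gr U$ is the Clifford algebra, over the central polynomial ring $\Sym(\lieH_{\rm even})$, of the quadratic map
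\[
q\colon\lieH_{\rm odd}\to\lieH_{\rm even},\qquad q(x)=x^2 .
\]
In characteristic different from $2$, the next lemma goes back to Aubry and Lemaire \cite{AL}. We include a proof that is valid in all characteristics.

\begin{lem}
\label{lem_domain}
The ring $\gr U$ is an Ore domain.
\end{lem}
\begin{proof}
The ring $\gr U$ is the directed union of the Clifford algebras $\Cl(W)$ generated by finite-dimensional subspaces $W_1\subseteq\lieH_{\rm odd}$ and $W_0\subseteq\lieH_{\rm even}$ with $q(W_1)\subseteq W_0$. Such an algebra is free of rank $2^n$ over the central subring $Z=\Sym W_0$, where $n=\dim W_1$. In particular it is noetherian. Noetherian domains are Ore, so it suffices to show that $\Cl(W)$ is a domain.

By Lemma \ref{lem_anisotropic}, $q(W_1)$ is a closed cone of dimension $n$ in $W_0$. Choose a subspace $W_0'\subseteq W_0$ of codimension $n$ that meets this cone only at the origin. The $n$ coordinates of the induced map $W_1\to W_0/W_0'$ are quadrics without a non-trivial common zero. They define an artinian complete intersection $Q$.

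The algebra $\Cl(W)/(W_0')$ is generated by $W_1$ and satisfies the relations of the quadratic dual of $Q$. Both algebras have Hilbert series $(1-t)^{-n}$, so they are equal. Since $Q$ is Koszul and artinian, its quadratic dual has finite global dimension. A basis of $W_0'$ is a central regular sequence in $\Cl(W)$, so $\Cl(W)$ has finite graded global dimension as well.

It follows that every finitely generated graded $\Cl(W)$-module has a finite resolution by finite free modules. Its rank over $Z$ is thus a multiple of $2^n$. Let $a\ne0$ be homogeneous. The left ideal $\Cl(W)a$ is non-zero and $Z$-torsion-free, so its rank is $2^n$. The left annihilator of $a$ then has rank $0$ and is $Z$-torsion-free, hence is zero. So $\Cl(W)$ is a domain.
\end{proof}

Let $D\supseteq U$ be the division ring given by Theorem \ref{thm_micro}, and put
\[
Y_0=B\otimes_UD .
\]
This is a left $B$-module and a non-zero finite-dimensional right $D$-vector space. The following splitting is the property of $D$ that we need.

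\begin{prop}
\label{prop_split}
Let $E$ be a finite-dimensional graded $B$-module, and let $v_0\in E$ be a non-zero element of degree $0$ annihilated by $B_+$. Then the map
\[
Y_0\longrightarrow E\otimes Y_0,\qquad w\longmapsto v_0\otimes w,
\]
is a split injection of left $B$-modules.
\end{prop}
\begin{proof}
Choose a homogeneous basis $v_0,\ldots,v_{m-1}$ of $E$. The left action of $U$ on the right $D$-space $E\otimes D$ is a homomorphism $\rho\colon U\to M_m(D)$. Filter $M_m(D)$ entrywise. Let $\sigma$ be the filtered automorphism of $U$ that multiplies an element of degree $i$ by $(-1)^i$.

For homogeneous $x\in\lieH$, formula \eqref{eq_tensor} says that $\rho(x)$ is the sum of $\operatorname{diag}(\sigma^{|v_i|}(x))$ and a matrix with entries in $k$. Hence for $u\in U$ of order $n$,
\[
\rho(u)\equiv\operatorname{diag}\bigl(\sigma^{|v_i|}(u)\bigr)\pmod{M_m(U_{\le n-1})}.
\]
As $M_m(D)$ is complete, $\rho(u)$ has an inverse with entries in $D_{\le-n}$. By Theorem \ref{thm_micro}, $\rho$ extends to $D$. So $E\otimes D$ is a left $D$-vector space.

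Let $D'$ be the set of those $a\in D$ that satisfy $\rho(a)(v_0\otimes f)=v_0\otimes af$ for all $f\in D$. This is a division subring containing $U$. The injection $D\to E\otimes D$, $f\mapsto v_0\otimes f$, is left $D'$-linear. It therefore splits over $D'$, and so over $U$. Applying $B\otimes_U-$, we obtain a split injection
\[
Y_0\longrightarrow B\otimes_U(E\otimes D).
\]

It remains to identify the target. The inclusion $E\otimes D\subseteq E\otimes Y_0$ induces a $B$-linear map $B\otimes_U(E\otimes D)\to E\otimes Y_0$, which is natural in $E$. It is bijective when $\dim E=1$. Both sides are exact in $E$, and $E$ has a graded filtration with one-dimensional factors. So the map is always bijective, and it turns our split injection into the one in the statement.
\end{proof}

\section{The test complex}
\label{sect_test}

Keep $j$, $D$ and $Y_0$ as in Section \ref{sect_division}, and let $S=D[t_1,\ldots,t_j]$. For $x\in A$, write $x^{(l)}\in B$ for the copy of $x$ in the $l$-th factor. Put
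\[
Y=Y_0[t_1,\ldots,t_j],
\]
graded by the degree in the variables. This is a finite free right $S$-module. It is also a graded left $A$-module, with $x_a$ acting as $\sum_lx_a^{(l)}t_l$. Indeed, this action is the iterated coproduct $A\to B$ followed by a rescaling of each factor.

The {\it test complex} is
\[
C=N\otimes_R\Lb(Y)=N\otimes Y .
\]
Its differential is
\[
d(f\otimes w)=\partial f\otimes w+(-1)^{|f|}\sum_ay_af\otimes x_aw .
\]
Thus $C$ is a complex of $R_\mm$-modules in cohomological degrees $\ge0$. The right action of $S$ commutes with $d$, each $t_l$ raises the cohomological degree by one, and $C$ is finitely generated over $S$.

For a minimal complex $G$ we set
\[
C(G)=G^*\otimes_RC .
\]
Its cohomology is a graded right $S$-module. As a complex of $D$-spaces, $C(G)$ is isomorphic to $\Hom_R(G,C)$, since only finitely many terms of $G$ contribute in each degree.

\begin{lem}
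\label{lem_fg}
If $F$ is the minimal free resolution of a finite module $M$, then $H(C(F))$ is a finitely generated $S$-module.
\end{lem}
\begin{proof}
The cohomology of $F^*\otimes_RN$ is dual to $H(M\otimes_RK)$, so it vanishes in degrees $>e$. Let $X\subseteq F^*\otimes_RN$ be the soft truncation in degrees $\le e$. It is a finite-dimensional subcomplex of $R$-modules, and the quotient $X'$ is acyclic and bounded below. Filter $X'\otimes_R\Lb(Y)$ by the degree in $Y$. This filtration is finite in each cohomological degree and has acyclic factors, so $X'\otimes_R\Lb(Y)$ is acyclic. Hence $C(F)$ has the same cohomology as $X\otimes_R\Lb(Y)$, which is finitely generated over $S$.
\end{proof}

The next proposition is the heart of the argument. It says that the tail of $C$ is a direct sum of shifted copies of the residue field.

\begin{prop}
\label{prop_tail}
There is an integer $n_0\ge0$ with the following property. The modules $H^p(C)$ with $p>n_0$ are annihilated by $\mm$, and in the derived category of $R_\mm\otimes D^{\rm op}$ there is a morphism
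\[
C\longrightarrow C''=\bigoplus_{p>n_0}H^p(C)[-p]
\]
that induces an isomorphism on $H^p$ for all $p>n_0$.
\end{prop}
\begin{proof}
\textsf{Step 1}: Let $E=E_r$ be as in \ref{subsect_dual}, and let $1\le i\le j$. We claim that the inclusion $Y=E_0\otimes Y\to E\otimes Y$ becomes a split injection of graded $A$-modules when $t_i$ is inverted.

Regard $E$ as a $B$-module through the $i$-th factor, so that $E\otimes Y_0$ is a $B$-module. Consider the degree-preserving bijection
\[
E\otimes Y[t_i^{-1}]\longrightarrow(E\otimes Y_0)[t_1,\ldots,t_j,t_i^{-1}],\qquad v\otimes wt^\gamma\longmapsto(v\otimes w)\,t^\gamma t_i^{|v|}.
\]
By \eqref{eq_tensor}, it transforms the action of $x_a$ into the action of $\sum_lx_a^{(l)}t_l$. Proposition \ref{prop_split} gives a $B$-linear retraction $E\otimes Y_0\to Y_0$. Applied to the coefficients of Laurent polynomials, it commutes with $\sum_lx_a^{(l)}t_l$. This proves the claim.

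\textsf{Step 2}: Apply $N\otimes_R\Lb(-)$. By Step 1, the natural map
\[
H(C)\longrightarrow H(\Lb(E_r)\otimes_RC)
\]
is injective after inverting any one of the variables. Its kernel therefore lies in the submodule $\Gamma\subseteq H(C)$ of elements annihilated by a power of $(t_1,\ldots,t_j)$. The module $\Gamma$ does not depend on $r$, and it is finite-dimensional over $D$ because $H(C)$ is finitely generated. Choose $n_0\ge0$ such that $\Gamma$ is zero in degrees $>n_0$.

The complexes $\Lb(E_r)$ exhaust a free resolution of $k$. Passing to the direct limit over $r$, we see that the natural morphism
\[
C\longrightarrow k\otimes^{\rm L}_RC
\]
is injective on $H^p$ for $p>n_0$.

\textsf{Step 3}: Compute $k\otimes_R^{\rm L}C$ with a semifree resolution of $C$ over $R_\mm\otimes D^{\rm op}$. The result is a complex of $D$-spaces on which $\mm$ acts as zero. It is thus isomorphic to the direct sum of its shifted cohomology modules. In each degree $p>n_0$, choose a $D$-linear projection onto the subspace $H^p(C)$. These projections give the required morphism.
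\end{proof}

Put $c_p=\dim_DH^p(C)$. For a minimal complex $G$ with ranks $b_n$, define
\[
\mu_n(G)=\sum_{p>n_0}c_pb_{n-p},\qquad\nu_n(G)=\sum_{p=0}^{n_0}c_pb_{n-p}.
\]
These numbers depend on $G$ only through its ranks.

\begin{cor}
\label{cor_estimate}
For every minimal complex $G$ and every $n$,
\[
\mu_n(G)-\nu_{n+1}(G)\le\dim_DH^n(C(G))\le\mu_n(G)+\nu_n(G).
\]
\end{cor}
\begin{proof}
Complete the morphism of Proposition \ref{prop_tail} to an exact triangle $C'\to C\to C''\to C'[1]$. Then $H^p(C')=H^p(C)$ for $p\le n_0$, and $H^p(C')=0$ for $p>n_0$. Filtering $G$ by homological degree gives
\[
\dim_DH^n\Hom_R(G,C')\le\nu_n(G).
\]
Since $G$ is minimal, $\Hom_R(G,C'')$ has zero differential, and its dimension in degree $n$ is $\mu_n(G)$. Now use the long exact sequence obtained by applying $\Hom_R(G,-)$ to the triangle.
\end{proof}

We also record the shape of $C(G)$ for a linear complex. The decomposition of $N$ in \ref{subsect_K} gives, for any minimal complex $G$,
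\[
C(G)=\bigoplus_{u=0}^sC(G)_u,\qquad C(G)_u=\Hom_R(G,k)\otimes N_u\otimes Y,
\]
once bases of the modules $G_n$ are chosen. If $G$ is linear, the differential lowers $u$ by exactly one. In that case $C(G)$ is a complex
\begin{equation}
\label{eq_shape}
0\to C(G)_s\to\cdots\to C(G)_0\to0
\end{equation}
of graded free $S$-modules. The operators $x_a$ map $Y$ into $Y(t_1,\ldots,t_j)$, so
\begin{equation}
\label{eq_fibre}
C(G)\otimes_SD=(G^*\otimes_RN)\otimes Y_0 .
\end{equation}

\section{Modules of finite complexity}
\label{sect_main}

We prove the following more precise form of Theorem \ref{thm_main}.

\begin{thm}
\label{thm_submodules}
Let $M$ be a finite module of finite complexity, and let $V=\Ext_R(M,k)$. Then $\lind_RM$ is finite. Moreover, every graded $A$-submodule $V'\subseteq V$ is finitely generated, and $h_R(-t)\sum_n(\dim_kV'_n)t^n$ is a polynomial.
\end{thm}
\begin{proof}
Let $d=\cx_RM$. Choose $j>s+d$, and take $D$, $S$, $C$ and $n_0$ as in Section \ref{sect_test}. Let $F$ be the minimal free resolution of $M$, and let $L=\linp F$. The complexes $F$ and $L$ have the same ranks, so they have the same numbers $\mu_n$ and $\nu_n$. Each $\nu_n$ is a fixed linear combination of $\beta_n(M),\ldots,\beta_{n-n_0}(M)$. Therefore
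\begin{equation}
\label{eq_small}
\sum_{m\le n}(\nu_m+\nu_{m+1})=O(n^d).
\end{equation}

\textsf{Step 1}: We show that $H(C(L))$ is $d$-finite.

The complexes $C(F)$ and $C(L)$ have the same underlying graded $S$-module. The entries of the differential of $F$ act on $N$ through $R/\mm^{s+1}$. Decomposing them into homogeneous components, we write the differential of $C(F)$ as $d_1+d_2+\cdots$, where $d_i$ lowers $u$ by $i$. Here $d_1$ is the differential of $C(L)$.

The finite filtration by $u$ thus gives a spectral sequence of graded $S$-modules from $H(C(L))$ to $H(C(F))$. So there are graded submodules
\[
T'\subseteq T\subseteq H(C(L))
\]
such that $T/T'$ is the associated graded module of a finite filtration of $H(C(F))$. By Lemma \ref{lem_fg}, $T/T'$ is finitely generated. Corollary \ref{cor_estimate}, applied to both $L$ and $F$, gives
\begin{align*}
\dim_DT'_n+\dim_D\bigl(H(C(L))/T\bigr)_n&=\dim_DH^n(C(L))-\dim_DH^n(C(F))\\
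&\le\nu_n+\nu_{n+1}.
\end{align*}
By \eqref{eq_small}, the modules $T'$ and $H(C(L))/T$ are $d$-small. Hence $H(C(L))$ is $d$-finite.

\textsf{Step 2}: Let $V'\subseteq V$ be a graded submodule, and let $G'$ and $G''$ be the linear complexes corresponding to $V'$ and $V/V'$. We show that $H(C(G'))$ is $d$-finite.

There is an exact sequence of complexes
\[
0\longrightarrow C(G')\longrightarrow C(L)\longrightarrow C(G'')\longrightarrow0 .
\]
The numbers $\mu_n$ and $\nu_n$ are additive on it. Let $T''$ be the kernel of $H(C(G'))\to H(C(L))$. The long exact sequence and Corollary \ref{cor_estimate} give
\begin{align*}
\dim_DT''_n&\le\dim_DH^n(C(G'))+\dim_DH^n(C(G''))-\dim_DH^n(C(L))\\
&\le\nu_n+\nu_{n+1}.
\end{align*}
So $T''$ is $d$-small. The quotient $H(C(G'))/T''$ embeds in $H(C(L))$, which is $d$-finite by Step 1. Hence $H(C(G'))$ is $d$-finite.

\textsf{Step 3}: By \eqref{eq_shape}, Proposition \ref{prop_criterion}(1) applies to $C(G')$. It shows that $C(G')\otimes_SD$ has finite-dimensional homology over $D$. By \eqref{eq_fibre}, $H((G')^*\otimes_RN)$ is finite-dimensional over $k$. Lemma \ref{lem_linear} now gives the assertions about $V'$. For $V'=V$ it also gives $H_n(L)=0$ for $n\gg0$, that is, $\lind_RM<\infty$.
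\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
A non-negatively graded module whose graded submodules are finitely generated is noetherian. So Theorem \ref{thm_submodules} gives (1), (2) and the first half of (3).

The poles of $P^R_M(t)$ are roots of $h_R(-t)$, which has integer coefficients and constant term $1$. Their reciprocals are therefore algebraic integers. The set of poles is stable under Galois conjugation, and none of them lies in the open unit disc because the Betti numbers grow polynomially. By Kronecker's theorem they are roots of unity. Hence $\beta_n(M)$ is eventually a quasi-polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gap}]
Take $j=s+1$ in Section \ref{sect_test}. We first note that $H(C)$ is infinite-dimensional over $D$. Otherwise it would be $0$-small, and Proposition \ref{prop_criterion}(2) with \eqref{eq_fibre} for $G=R$ would give $H(N)=0$, although $H_0(K)=k$.

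Put $c=1+\sum_{p\le n_0}c_p$, and choose $\ell$ such that $\sum_{n_0<p<\ell}c_p\ge3c$. These numbers depend only on $R$. We show that any $\alpha$ with $1<\alpha<2^{1/\ell}$ has the required property.

Let $F$ be the minimal free resolution of $M$, and put $\sigma_r=\sum_{n\le r}\beta_n(M)$. By Lemma \ref{lem_fg}, we have $\dim_DH^n(C(F))=O(n^{j-1})$. Sum the first inequality of Corollary \ref{cor_estimate} over $n<r+\ell$, and divide by $c$. We get a constant $\kappa>0$, depending on $M$, such that
\begin{equation}
\label{eq_double}
3\sigma_r\le\sigma_{r+\ell}+\kappa r^j\qquad\text{for all $r\ge1$}.
\end{equation}
If $\sigma_r<\kappa r^j$ for all $r\gg0$, then $M$ has finite complexity, and Theorem \ref{thm_main} applies.

Otherwise $\sigma_r\ge\kappa r^j$ for some $r$ with $(1+\ell/r)^j\le2$. Then \eqref{eq_double} gives
\[
\sigma_{r+\ell}\ge2\sigma_r\ge\kappa(r+\ell)^j,
\]
and we may iterate. So $\sigma_n$ is bounded below by a positive multiple of $2^{n/\ell}$ for $n\gg0$. Using \eqref{eq_double} once more, we obtain
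\begin{equation}
\label{eq_window}
\beta_{n+1}(M)+\cdots+\beta_{n+\ell}(M)\ge\sigma_n\qquad\text{for $n\gg0$}.
\end{equation}

By the uniform Artin--Rees theorem of Aberbach, Hosry and Striuli \cite{AHS}, there is an integer $a$ such that $\mm^aF_n\cap\partial F_{n+1}\subseteq\mm\,\partial F_{n+1}$ for all $n\ge\dim R$. For these $n$ it follows that
\[
\beta_{n+1}(M)\le\dim_k(R/\mm^a)\,\beta_n(M);
\]
see also \cite{Ki}. Together with \eqref{eq_window}, this bounds $\beta_n(M)$ below by a positive multiple of $\sigma_n$. Hence $\beta_n(M)\ge\alpha^n$ for $n\gg0$.
\end{proof}

We list some consequences. The second one applies, for instance, to every Koszul algebra whose $h$-polynomial has only real roots.

\begin{cor}
\label{cor_consequences}
Let $R$ be a Koszul algebra, and let $M$ be a finite module of finite complexity.
\begin{enumerate}[\quad\rm(1)]
\item The complexity of $M$ is at most the multiplicity of $-1$ as a root of $h_R(t)$.
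\item If $h_R(t)$ vanishes at no root of unity other than $-1$, then $\beta_n(M)$ is eventually a polynomial in $n$. In particular it is eventually non-decreasing.
\item If $M$ is graded, then for each $i$ the function $n\mapsto\dim_k\Tor^R_n(k,M)_{n+i}$ is eventually a quasi-polynomial.
\end{enumerate}
\end{cor}
\begin{proof}
The complexity of $M$ is the largest order of a pole of $P^R_M(t)$. As the coefficients are non-negative, this order is attained at $t=1$. So (1) follows from Theorem \ref{thm_main}(3).

Under the hypothesis of (2), the only possible pole is $t=1$. Thus $\beta_n(M)$ is eventually a polynomial, and a polynomial with non-negative values is eventually non-decreasing.

The function in (3) is the Hilbert function of a direct summand of the $A$-module $\Ext_R(M,k)$. Apply Theorem \ref{thm_submodules} to this summand, and argue as in the proof of Theorem \ref{thm_main}.
\end{proof}

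\begin{cor}
Let $R$ be a Koszul algebra, and let $M$ be a finite module. The Bass numbers $\dim_k\Ext^n_R(k,M)$ either are at least $\alpha^n$ for $n\gg0$, for some $\alpha>1$, or are eventually given by a quasi-polynomial.
\end{cor}
\begin{proof}
The ring $R_\mm$ has a dualizing complex $\omega$. Up to a shift, the Bass numbers of $M$ are the Betti numbers of ${\rm R}\Hom_{R_\mm}(M,\omega)$. This complex has bounded homology, so the tail of its minimal free resolution resolves a finite module. Apply Theorem \ref{thm_gap} to that module.
\end{proof}

\begin{rem}
Let $R=k[x,y,z,u]/(x^2,xy,y^2,z^2,zu,u^2)$ be the bad Koszul algebra of Roos \cite{Roos05}. Nguyen \cite{Ng} showed that the ideal $(x-z)$ has infinite linearity defect, although its linear strand has rank one in every homological degree. So in Theorem \ref{thm_main} it is not enough to assume that one strand of the resolution grows polynomially. In the proof, the growth of all the strands together enters through \eqref{eq_small}.
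\end{rem}

The Koszul property enters our argument through the construction of $C$, including Lemma \ref{lem_anisotropic}, and through the linear part, which computes the Poincar\'e series by an Euler characteristic. We have no substitute for these over other rings.

\begin{quest}
Does every module of finite complexity over a noetherian local ring have a rational Poincar\'e series?
\end{quest}

B{\o}gvad and Halperin \cite{BH} proved that $\Ext_R(k,k)$ is noetherian only if $R$ is a complete intersection, that is, only if $k$ has finite complexity. This suggests a converse to Theorem \ref{thm_main}(2).

\begin{quest}
Let $M$ be a finite module over a Koszul algebra $R$. If $\Ext_R(M,k)$ is noetherian over $\Ext_R(k,k)$, is $\cx_RM$ finite?
\end{quest}

\end{document}
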